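\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\mm}{\mathfrak m}
\newcommand{\te}{\otimes}
\newcommand{\ee}{\mathbf e}
\newcommand{\gM}{\mathcal M}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Uniqueness of pure resolutions]{Pure resolutions are unique up to multiples and deformation}
\author{Claude}
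\date{Autonomous unpublished manuscript}
\keywords{pure resolution, Boij-S\"oderberg decomposition, Betti numbers, deformation, equivariant resolution}
\subjclass[2020]{Primary: 13D02; Secondary: 13D10, 14D23}

\begin{abstract}
In characteristic zero we attach to each irreducible representation $L$ of $GL(n)$ a one-parameter family of exact functors on graded modules over the polynomial ring in $n$ variables. One member is $M \mapsto M \te L$, and a very general member multiplies the Betti numbers, homology and cohomology of every complex by $\dim L$. A special member turns pure resolutions into direct sums of equivariant ones. It follows that any two Cohen-Macaulay modules with pure resolutions of the same type have multiples which deform into each other with constant Betti diagram. For modules of finite length we determine the limit homotopy type of the moduli spaces. We also realize the Boij-S\"oderberg decomposition of a Cohen-Macaulay module by such deformations of a multiple, whenever at most two terms of its resolution are generated in more than one degree.
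\end{abstract}
\maketitle

\section*{Introduction}

\noindent{\bf Pure resolutions} of Cohen-Macaulay modules,
\[ S(-e_0)^{\beta_0} \leftarrow S(-e_1)^{\beta_1} \leftarrow \cdots \leftarrow S(-e_c)^{\beta_c}, \]
are the building blocks of Boij-S\"oderberg theory. The Betti diagram of any graded Cohen-Macaulay module over the polynomial ring $S$ is a positive rational combination of their diagrams, in a unique way if the degree sequences are required to form a chain, \cite{BS}, \cite{ES}.

By J.Herzog and M.K\"uhl \cite{HK}, the degree sequence $\ee = (e_0, \ldots, e_c)$ determines the Betti numbers up to a scalar. It is far from determining the module. There are the equivariant modules $E_\ee$ of D.Eisenbud, G.Fl{\o}ystad and J.Weyman \cite{EFW}, the modules of Eisenbud and F.-O.Schreyer \cite{ES}, the tensor complexes of \cite{BEKS}, and the squarefree modules of \cite{Fl}. Their ranks differ, and they may move in families. In \cite{Fl} Fl{\o}ystad extends pure resolutions to triplets of pure complexes and conjectures that their Betti numbers are again unique. Here we ask, in the classical case, to what extent the {\it modules} are unique.

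\medskip
\noindent{\bf Lifting the decomposition.}
The Boij-S\"oderberg decomposition is a numerical identity. D.Erman and S.Sam \cite[Sec.~2]{ErS2} single out as the main conceptual question of the theory whether it comes from a decomposition of the module. They name three obstacles: the coefficients have denominators, the pure modules have moduli, and the pieces must be fitted together. Their test case is $M = \kk[x,y]/(x,y^2)$, where
\[ 3\beta(M) = \beta(M') + \beta(M'') \]
with $M'$ and $M''$ pure of types $(0,2,3)$ and $(0,1,3)$. As observed by Sam and Weyman \cite{SW}, no multiple of $M$ has a corresponding filtration. Erman and Sam ask for an operation on modules, other than direct sum, which clears such denominators.

\medskip
\noindent{\bf The main idea} is to change the module structure on a multiple of $M$. Let $S = \kk[x_1, \ldots, x_n]$ with $\kk$ of characteristic zero, and let $L$ be an irreducible representation of $GL(n)$, on which the matrix units $E_{ih}$ act. For any graded module $M$ and any scalar $a$, the operators
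\[ m \te v \ \longmapsto\ (a + \deg m)\, x_i m \te v + \sum_h x_h m \te E_{ih}v, \qquad i = 1, \ldots, n, \]
commute on $M \te L$. They define a new graded module $\Psi_a(M)$, with the following properties.
\begin{itemize}
\item As $a \to \infty$ it tends to the direct sum of $\dim L$ copies of $M$.
\item For $a \notin \ZZ$ the functor $\Psi_a$ multiplies the three invariants $(B,H,C)$ of \cite{Fl}, Betti numbers, homology and cohomology, by $\dim L$.
\item For $a = 0$ it splits each free module of rank one into at most two syzygy modules of an equivariant module $E_\ee$.
\end{itemize}
For the test case and $L = \mathfrak{sl}_2$ one finds $\Psi_0(M) = M' \oplus M''$, Example \ref{ExTest}.

\medskip
\noindent{\bf Uniqueness of pure resolutions.}
Write $M \sim N$ if $M$ and $N$ are joined by a chain of flat families, over open subsets of affine spaces, along which the Betti diagram is constant. We prove the following for every degree sequence $\ee$.
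\begin{itemize}
\item Every Cohen-Macaulay module with a pure resolution of type $\ee$ has a multiple which is $\sim$ a direct sum of copies of $E_\ee$, Theorem \ref{ThmUnique}.
\item For modules of finite length the deformation is functorial. Over $\CC$ their moduli spaces therefore have, in the limit over multiples, the same weak homotopy type as the classifying spaces $BGL(b)$, Theorem \ref{ThmModuli}.
\end{itemize}
So up to multiples and deformation, all the constructions above give the same graded module.

\medskip
\noindent{\bf Deformation to the decomposition.}
Call a column of a Betti diagram {\it mixed} if it has more than one nonzero entry. For a Cohen-Macaulay module $M$ we show the following.
\begin{itemize}
\item If $M$ has finite length and one mixed column, then for a suitable $L$ the module $\Psi_0(M)$ {\it is} the direct sum of equivariant modules predicted by the decomposition, Theorem \ref{ThmOne}.
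\item If at most two columns are mixed, then a multiple of $M$ is $\sim$ that direct sum, Theorem \ref{ThmTwo}.
\end{itemize}
The second statement covers, for instance, all level modules of codimension three. We do not settle the lifting question for arbitrary Betti diagrams, nor in positive characteristic. Our deformations do not keep a multigrading, and we make no claim about general triplets or about the cone of all data $(B,H,C)$.

\medskip
\noindent{\bf Earlier work.}
For modules, Eisenbud, Erman and Schreyer \cite{EES} give numerical conditions under which $M$ itself is filtered by pure modules. They also discuss the use of deformations. Closest to our results is the work of Erman and Sam \cite{ErS1} on vector bundles. They construct Fourier-Mukai transforms which clear denominators, send supernatural bundles to sums of equivariant ones, and split certain other bundles. The plan of using an equivariant transform is theirs. What we add is a transform for modules, and a family which joins it to a multiple of the identity.

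When $M$ is free, the operators above are well known in Lie theory. They are part of the action of $\mathfrak{sl}_{n+1}$ on polynomial tensor fields, see G.Shen \cite{Sh}. The values of the parameter where this action is reducible are studied by Y.Zhao and X.Xu \cite{ZX}. Our point is that these particular operators involve no derivative other than the Euler operator, and so make sense on every graded module.

\medskip
\noindent{\bf Organization of article.}
Section \ref{SecTwist} defines the functors and treats the general member of the family. Section \ref{SecSpecial} describes the special member on free modules. Section \ref{SecUnique} deals with one mixed column and proves the uniqueness of pure resolutions. Section \ref{SecTwo} deals with two mixed columns.

\section{Twisting graded modules by a representation}
\label{SecTwist}

In this section we introduce the functors $\Psi_a$ and compute them on free modules. We deduce that for general $a$ they only rescale the homological invariants.

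\subsection{The functors}
Let $\kk$ be a field of characteristic zero, $V$ a vector space with basis $x_1, \ldots, x_n$, where $n \geq 1$, and $S = \Sym(V)$ with graded maximal ideal $\mm$. Modules are $\ZZ$-graded and homomorphisms have degree zero. We write
\[ T_i(M) = \Tor_i^S(M,\kk), \qquad \beta_{i,j}(M) = \dim T_i(M)_j, \]
and say that the degree $j$ {\it occurs in column} $i$ if $\beta_{i,j}(M) \neq 0$. The $i$'th syzygy module in the minimal resolution is $Z_i(M)$, with $Z_0(M) = M$.

For a dominant weight $\mu$ let $L_\mu$ be the corresponding irreducible rational representation of $GL(V)$. To a set of $n$ integers $D = \{d_1 < \cdots < d_n\}$ we attach the dominant weight
\[ \lambda(D) = (1 - d_1,\, 2 - d_2,\, \ldots,\, n - d_n). \]
We fix $D$ and put $\lambda = \lambda(D)$, $L = L_\lambda$ and $\ell = \dim L$. Let $E_{ih} \in \mathfrak{gl}(V)$ be the matrix unit taking $x_h$ to $x_i$.

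For a graded module $M$ and $a \in \kk$, define operators of degree one on $M \te L$ by
\begin{equation} \label{EqX}
X_i(m \te v) = (a+e)\, x_i m \te v + \sum_h x_h m \te E_{ih} v, \qquad m \in M_e .
\end{equation}

\begin{lemma}
The operators $X_1, \ldots, X_n$ commute.
\end{lemma}

\begin{proof}
Put $A_i = \sum_h x_h \te E_{ih}$ and $c = a+e$. The $A_i$ commute with the variables, so on $M_e \te L$ we have
\[ X_k X_i = c(c+1)x_kx_i + c(x_kA_i + x_iA_k) + x_kA_i + A_kA_i. \]
Hence $[X_k,X_i] = x_kA_i - x_iA_k + [A_k,A_i]$. This vanishes because
\[ [A_k,A_i] = \sum_{g,h} x_hx_g \te (\delta_{hi}E_{kg} - \delta_{gk}E_{ih}) = x_iA_k - x_kA_i. \qedhere \]
\end{proof}

\begin{definition}
The module $\Psi_a M$ is the graded vector space $M \te L$ with $x_i$ acting as $X_i$. We write $\Psi$ for $\Psi_0$, and $\Psi^D$ when $D$ needs to be shown.
\end{definition}

The functor $\Psi_a$ is exact, commutes with direct sums, and multiplies Hilbert functions by $\ell$. It does not commute with shifts of the grading.

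\begin{example} \label{ExTest}
Let $M = \kk[x_1,x_2]/(x_1,x_2^2)$ and $D = \{0,3\}$. Then $\lambda = (1,-1)$ and $L = \mathfrak{sl}_2$. The module $\Psi M$ has a copy of $L$ in degrees $0$ and $1$, and $X_1, X_2$ act as $E_{12}, E_{22}$. With $u = E_{21}$, $h = E_{11} - E_{22}$ and $w = E_{12}$ we get
\[ X_1u = h, \quad X_2u = u, \qquad X_1h = -2w, \quad X_2h = 0, \qquad X_1w = 0, \quad X_2w = -w. \]
So $u$ generates a summand $S/\mm^2$, which is pure of type $(0,2,3)$. The elements $h, w$ generate a complement, which is pure of type $(0,1,3)$.
\end{example}

For $M$ of finite length let $M^\vee = \Hom_\kk(M,\kk)$. Recall that $\beta_{i,j}(M^\vee) = \beta_{n-i,n-j}(M)$.

\begin{lemma} \label{LemDual}
Let $M$ have finite length and let $D' = \{ n-d \mid d \in D\}$. Then $(\Psi^D M)^\vee \cong \Psi^{D'}(M^\vee)$.
\end{lemma}

\begin{proof}
Let $f \in M^\vee$ have degree $-e-1$ and let $\varphi \in L^*$. The transpose of $X_i$ sends $f \te \varphi$ to
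\[ e\, x_if \te \varphi - \sum_h x_hf \te E_{ih}\varphi = -\Big( (\deg f)\, x_if \te \varphi + \sum_h x_hf \te (E_{ih} + \delta_{ih})\varphi \Big). \]
Up to sign this is (\ref{EqX}) for $a = 0$ and the representation $L^* \te \det$, whose highest weight is $\lambda(D')$. The sign is removed by multiplying the odd degrees by $-1$.
\end{proof}

\subsection{Free modules}
By Pieri's rule $S(-j) \te L$ is the direct sum, without multiplicities, of the $L_\mu$ with
\begin{equation} \label{EqPieri}
\mu_1 \geq \lambda_1 \geq \mu_2 \geq \lambda_2 \geq \cdots \geq \mu_n \geq \lambda_n .
\end{equation}
The component $L_\mu$ lies in degree $j + |\mu| - |\lambda|$. Multiplication by $x_i$ is a sum $\sum_r x_i^{(r)}$, where $x_i^{(r)}$ takes $L_\mu$ to $L_{\mu + \epsilon_r}$ and $\epsilon_r$ is the $r$'th coordinate vector. It is zero if $\mu + \epsilon_r$ does not satisfy (\ref{EqPieri}).

\begin{lemma} \label{LemCoeff}
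On the component $L_\mu$ of $\Psi_a S(-j)$ we have
\[ X_i = \sum_r (a + j + \mu_r - r + 1)\, x_i^{(r)}. \]
\end{lemma}

\begin{proof}
Let $\Omega = \sum_{g,h} x_g\partial_h \te E_{hg}$ act on $S \te L$. Then $[\Omega, x_i] = \sum_h x_h \te E_{ih}$. So $X_i = (a+j+p)x_i + [\Omega,x_i]$ on $S_p \te L$.

The Casimir element $\sum E_{gh}E_{hg}$ acts on $L_\mu$ by $C(\mu) = \sum_r \mu_r(\mu_r + n + 1 - 2r)$. Hence $\Omega$ acts on $L_\mu \subseteq S_p \te L$ by the scalar
\[ \tfrac12 \big( C(\mu) - C(\lambda) - p(p+n-1) \big). \]
Passing from $(\mu,p)$ to $(\mu + \epsilon_r, p+1)$ increases this scalar by $\mu_r - r + 1 - p$.
\end{proof}

Let $\theta$ be the operator which multiplies $L_\mu$ by
\begin{equation} \label{EqTheta}
\theta(\mu) = \prod_{r=1}^n \ \prod_{u = \lambda_r}^{\mu_r - 1} (a + j + u - r + 1).
\end{equation}
The lemma says that $\theta x_i = X_i \theta$. Thus $\theta : S(-j) \te L \to \Psi_a S(-j)$ is a homomorphism. It is bijective in every degree where no factor in (\ref{EqTheta}) vanishes.

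\begin{lemma} \label{LemTor}
Let $M$ be finitely generated and $e$ an integer. Suppose that $T_*(\Psi_a S(-j))_e = 0$ for every $j < e$ occurring in the Betti diagram of $M$. Then $\beta_{i,e}(\Psi_a M) = \ell\, \beta_{i,e}(M)$ for all $i$.
\end{lemma}

\begin{proof}
Let $F$ be the minimal resolution of $M$. Consider the degree $e$ part of the spectral sequence $T_h(\Psi_a F_i) \Rightarrow T_{h+i}(\Psi_a M)$. A summand $S(-j)$ of $F_i$ contributes nothing if $j \neq e$. If $j = e$ it contributes a copy of $L$ with $h = 0$. By minimality the generators of degree $e$ map into summands with $j < e$, so all differentials vanish.
\end{proof}

\subsection{The general twist}
As in \cite{Fl}, a bounded complex $F$ of finitely generated free modules has three sets of invariants: the Betti numbers $B$, the Hilbert functions $H$ of its homology, and the Hilbert functions $C$ of the homology of $\Hom_S(F,\omega_S)$.

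\begin{proposition}
If $a \notin \ZZ$, then $\Psi_a F$ is a complex of free modules, and its invariants $(B,H,C)$ are $\ell$ times those of $F$.
\end{proposition}

\begin{proof}
By (\ref{EqTheta}) the functor $\Psi_a$ takes free modules to free modules. For $G$ free of any rank we have $\Psi_a G \te_S \kk \cong (G \te_S \kk) \te L$, naturally in $G$. This gives the claim for $B$, and also shows that $T_i(\Psi_a N) \cong T_i(N) \te L$ for every graded module $N$. The claim for $H$ is exactness.

By local duality, $C$ records the local cohomology of $F$. Let $\check F \to F$ be the projection from the extended \v{C}ech complex. Each term $N$ of its kernel has $T_*(N) = 0$. Then $T_*(\Psi_a N) = 0$, and so $\Psi_a N$ has no local cohomology. The homology of $\Psi_a \check F$ is $\Psi_a H^*_\mm(F)$, which is $\mm$-torsion by (\ref{EqX}). Hence $H^*_\mm(\Psi_a F) \cong \Psi_a H^*_\mm(F)$.
\end{proof}

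\begin{definition}
Consider flat families of finitely generated graded $S$-modules, over open subsets of affine spaces, in which all fibers have the same Betti diagram. We let $\sim$ be the equivalence relation generated by being fibers of one such family at $\kk$-rational points.
\end{definition}

This relation is compatible with direct sums and, for modules of finite length, with $M \mapsto M^\vee$.

For $t \in \kk$ let $M^{(t)}$ be $M \te L$ with $x_i$ acting as $(1-t)x_i + tX_i$, where $X_i$ is taken with $a = 0$. For $t \neq 0$ these operators are $t$ times the operators (\ref{EqX}) with $a = (1-t)/t$, so $M^{(t)} \cong \Psi_a M$. We get a flat family over the affine line with
\[ M^{(0)} = M^{\oplus \ell}, \qquad M^{(1)} = \Psi M. \]

\begin{proposition} \label{ProLine}
Let $M$ have finite length and live in degrees $[u,v]$.
\begin{itemize}
\item[a.] We have $\beta(M^{(t)}) = \ell\, \beta(M)$ for all $t$ outside a finite set. This set does not contain $0$ and depends only on $D$, $u$ and $v$.
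\item[b.] We have $\beta(\Psi M) \geq \ell\, \beta(M)$ entrywise. If equality holds, then $M^{\oplus \ell} \sim \Psi M$.
\end{itemize}
\end{proposition}

\begin{proof}
The Betti numbers of $M$ and of $\Psi_a M$ lie in degrees $[u,v+n]$. For $j$ in this range, only finitely many factors occur in (\ref{EqTheta}) in degrees $\leq v+n$, and each vanishes for one value of $a$. For all other $a$, the module $\Psi_a S(-j)$ agrees with a free module in degrees $\leq v+n$. So Lemma \ref{LemTor} applies to every $e \leq v+n$. This proves a.

Betti numbers are dimensions of Koszul homology, so they are upper semicontinuous in $t$. Hence b. follows from a.
\end{proof}

\section{The special twist and equivariant pure resolutions}
\label{SecSpecial}

At $a = 0$ one of the coefficients in Lemma \ref{LemCoeff} may vanish. We show that the free module then falls apart into two syzygy modules of an equivariant pure resolution.

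\subsection{Equivariant pure resolutions}
In our notation the construction of \cite[Sec.~3]{EFW} reads as follows, after tensoring with a power of the determinant.

\begin{theorem}[Eisenbud, Fl{\o}ystad, Weyman] \label{ThmEFW}
For each set of integers $\ee = \{e_0 < \cdots < e_n\}$ there is a $GL(V)$-equivariant module $E_\ee$ of finite length, whose minimal resolution $G$ is equivariant with terms
\[ G_i = S(-e_i) \te L_{\lambda(\ee \setminus \{e_i\})}, \qquad i = 0, \ldots, n. \]
\end{theorem}

By Pieri's rule the map $G_1 \to G_0$ is unique up to a scalar, so this determines $E_\ee$. Dualizing $G$ then shows that $E_\ee^\vee \cong E_{n - \ee}$. For a degree sequence of length $c < n$ we let $E_\ee$ be the module over the first $c$ variables, extended to $S$.

\begin{definition}
For $0 \leq s \leq n$, the {\it $s$'th gap} of $D$ is the set of integers $j \notin D$ such that exactly $s$ elements of $D$ are less than $j$. For $j \notin D$ we put $P_j = E_{D \cup \{j\}}$.
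\end{definition}

If $j$ is in the $s$'th gap, then the $s$'th term in the resolution of $P_j$ is $S(-j) \te L$. The degree $d_k$ occurs in column $k-1$ when $k \leq s$, and in column $k$ when $k > s$.

\subsection{Splitting of free modules}

\begin{proposition} \label{ProSplit}
\mbox{}
\begin{itemize}
\item[a.] If $j \in D$ or $j > d_n$, then $\Psi S(-j) \cong S(-j) \te L$.
\item[b.] If $j$ is in the $s$'th gap and $s < n$, then
\[ \Psi S(-j) \cong Z_s(P_j) \oplus Z_{s+1}(P_j). \]
\end{itemize}
\end{proposition}

\begin{proof}
Put $d_0 = -\infty$ and $\lambda_0 = \infty$. In the $r$'th group of factors in (\ref{EqTheta}) we have $\lambda_r \leq u \leq \lambda_{r-1} - 1$. So $j + u - r + 1$ runs through the integers from $j - d_r + 1$ to $j - d_{r-1} - 1$. It takes the value zero if and only if $d_{r-1} < j < d_r$. This proves a.

In case b. the only vanishing factor has $r = s+1$ and $u = s-j$. Let $U \subseteq S(-j) \te L$ be the submodule which is the sum of the $L_\mu$ with $\mu_{s+1} > s-j$. The coefficient in Lemma \ref{LemCoeff} is zero exactly on the maps which enter $U$ from a component outside $U$. Hence (\ref{EqTheta}), with the vanishing factor omitted, defines an isomorphism
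\[ \big( (S(-j) \te L)/U \big) \oplus U \longrightarrow \Psi S(-j). \]

It remains to show that $U$ is the image of $G_{s+1} \to G_s = S(-j) \te L$ in the resolution of $P_j$. The weight of the generators of $G_{s+1}$ is $\lambda$ with the entry $\lambda_{s+1}$ raised to $s+1-j$. By (\ref{EqPieri}), the components of $G_s$ which also occur in $G_{s+1}$ are exactly those of $U$.

None of these occurs in $G_{s+2}$. Indeed, if $s+2 \leq n$, the components of $G_{s+2}$ have $\mu_{s+2} \geq s+2-d_{s+1} = \lambda_{s+1} + 1$, while those of $G_s$ have $\mu_{s+2} \leq \lambda_{s+1}$. By exactness at $G_{s+1}$, each component of $U$ is therefore in the image.
\end{proof}

\begin{corollary} \label{CorOutside}
Let $M$ be finitely generated. Then $\beta_{i,e}(\Psi M) = \ell\, \beta_{i,e}(M)$ for all $i$ in each of the following cases.
\begin{itemize}
\item[a.] $e \notin D$.
\item[b.] Every degree less than $e$ in the Betti diagram of $M$ belongs to $D$.
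\end{itemize}
\end{corollary}

\begin{proof}
By Proposition \ref{ProSplit}, the Betti numbers of $\Psi S(-j)$ lie in the degrees $D \cup \{j\}$, and only in degree $j$ if $j \in D$. Now apply Lemma \ref{LemTor}.
\end{proof}

So for every module $M$ of finite length, $\Psi M$ is a flat degeneration of $M^{\oplus \ell}$ whose Betti diagram can differ only in the $n$ degrees of $D$. It may do so. For $n = 1$ and $D = \{1\}$ we have $\Psi(\kk[x]/(x^2)) = \kk \oplus \kk(-1)$.

\section{Uniqueness of pure resolutions}
\label{SecUnique}

We now compute $\Psi M$ when at most one column of the Betti diagram of $M$ is mixed and $D$ is suitably chosen. The uniqueness of pure resolutions is a special case.

\subsection{Auxiliary results on modules of finite length}
Let $M \neq 0$ have finite length. Let $m_i$ and $t_i$ be the least and the greatest degree occurring in column $i$. By minimality of the resolution and of its dual,
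\begin{equation} \label{EqMono}
m_0 < m_1 < \cdots < m_n, \qquad t_0 < t_1 < \cdots < t_n .
\end{equation}

We say that $M$ is {\it of type $s$} if every degree outside $D$ in its Betti diagram occurs only in column $s$ and belongs to the $s$'th gap. If no column other than the $s$'th is mixed, then by (\ref{EqMono}) the module $M$ is of type $s$ for the set $D$ of degrees in the other columns. Conversely we have the following.

\begin{lemma} \label{LemType}
Let $M$ be of type $s$. Then $d_k$ occurs only in column $k-1$ if $k \leq s$, and only in column $k$ if $k > s$. The Betti diagram is determined by column $s$.
\end{lemma}

\begin{proof}
The $n+1$ distinct numbers $m_i$ cannot all be in $D$. So $m_s$ is in the $s$'th gap, and the other $m_i$ are the elements of $D$ in increasing order. The same holds for the $t_i$, which gives the first claim. The Herzog-K\"uhl equations $\sum_{i,j} (-1)^i j^h \beta_{i,j} = 0$ for $0 \leq h < n$ then form a Vandermonde system for the $n$ entries with degrees in $D$.
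\end{proof}

\begin{lemma} \label{LemExtend}
Let $P$ have finite length, and let
\[ 0 \to Z \to F'_{p-1} \to \cdots \to F'_0 \to X \to 0 \]
be exact, with the $F'_i$ free and generated in degrees belonging to $D$. Let $p \leq s < n$ and let $\alpha : Z_s(P) \to Z$ be a homomorphism. Then there is a class in $\Ext^{s-p}_S(P,X)_0$ such that, for each $j \notin D$, the induced map
\[ T_s(P)_j \longrightarrow T_p(X)_j = T_0(Z)_j \]
is, up to sign, the map given by $\alpha$ on generators.
\end{lemma}

\begin{proof}
Continue $F'$ by a minimal resolution of $Z$, and let $G$ be the minimal resolution of $P$. Lift $\alpha$ to maps $\phi_i : G_i \to F'_{i-s+p}$ for $i \geq s$. The composition $\partial\phi_s$ is a cocycle in $\Hom(G,F'_{p-1})$. Since $\Ext^i_S(P,S) = 0$ for $i < n$, it equals $\phi_{s-1}\partial$ for some $\phi_{s-1}$. Then $\partial\phi_{s-1}$ is a cocycle, and we continue in this way down to $\phi_{s-p} : G_{s-p} \to F'_0$. This chain map gives the class. The equality $T_p(X)_j = T_0(Z)_j$ holds because $F'_{p-1}$ has no generators of degree $j$.
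\end{proof}

The lemma will be applied as follows.

\begin{lemma} \label{LemClass}
Let $M$ have finite length and let $p \leq s < n$. Suppose that all degrees in the columns $i < p$ belong to $D$, and that the degrees outside $D$ in column $p$ belong to the $s$'th gap. Put
\[ P = \bigoplus_{j \notin D} T_p(M)_j \te P_j . \]
Then there is a class in $\Ext^{s-p}_S(P,\Psi M)_0$ which induces isomorphisms $T_s(P)_j \to T_p(\Psi M)_j$ for all $j \notin D$.
\end{lemma}

\begin{proof}
Let $F$ be the minimal resolution of $M$. By Proposition \ref{ProSplit}, the modules $\Psi F_i$ with $i < p$ are free with generators in degrees from $D$. Moreover $Z_s(P)$ is a direct summand of $\Psi F_p$, and its complement has all generators in degrees from $D$. Let $\alpha$ be the composition
\[ Z_s(P) \to \Psi F_p \to \Psi Z_p(M). \]
The second map is surjective, so $\alpha$ is surjective on $T_0(-)_j$ for $j \notin D$. Both sides have dimension $\ell\, \beta_{p,j}(M)$, the right side by Corollary \ref{CorOutside}. Now apply Lemma \ref{LemExtend} with $F'_i = \Psi F_i$.
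\end{proof}

\subsection{Modules with one mixed column}

\begin{theorem} \label{ThmOne}
Let $M$ be a module of finite length of type $s$. Then
\[ \Psi M \cong \bigoplus_{j \notin D} T_s(M)_j \te P_j , \]
and this module has Betti diagram $\ell\, \beta(M)$. In particular it is $\sim M^{\oplus \ell}$.
\end{theorem}

The degree sequences $D \cup \{j\}$ form a chain. So this direct sum realizes $\ell$ times the Boij-S\"oderberg decomposition of $\beta(M)$.

\begin{proof}
Let $P$ be the right side and $X = \Psi M$. Both are of type $s$, and their $s$'th columns are $\ell$ times that of $M$. For $X$ this follows from Corollary \ref{CorOutside}. By Lemma \ref{LemType} both have Betti diagram $\ell\, \beta(M)$. Hence $X \sim M^{\oplus \ell}$ by Proposition \ref{ProLine}.

Suppose $s < n$. Lemma \ref{LemClass} with $p = s$ gives a homomorphism $P \to X$ which is bijective on $T_s$. Lift it to the minimal resolutions. Suppose the lift is bijective on the terms in position $i-1 \geq s$. Then $Z_i(P) \to Z_i(X)$ is injective. Both modules are generated in the single degree $d_i$, by the same number of elements. So the lift is also bijective in position $i$.

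By induction the map is bijective on $T_n$, that is, on socles. Therefore $P \to X$ is injective. It is bijective since the lengths agree.

If $s = n$, then $M^\vee$ is of type $0$ for the set $D'$. The result follows from the previous case by Lemma \ref{LemDual}, since $E_\ee^\vee \cong E_{n-\ee}$.
\end{proof}

\begin{remark} \label{RemCanon}
For $s = 0$ and a single generating degree $j$, the isomorphism is canonical. It is obtained by applying $\Psi$ to $M_j \te S(-j) \to M$ and restricting to the summand $M_j \te P_j$.
\end{remark}

Modules of positive dimension are reduced to the case of finite length by a standard degeneration.

\begin{lemma} \label{LemReduce}
Let $M$ be Cohen-Macaulay of codimension $c$. Then $M \sim \overline M \te \kk[x_{c+1}, \ldots, x_n]$ for a module $\overline M$ of finite length over $\kk[x_1, \ldots, x_c]$ with the same Betti diagram.
\end{lemma}

\begin{proof}
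The translates of $M$ by $GL(n)$ form one family. So we may assume that $x_{c+1}, \ldots, x_n$ is a regular sequence on $M$. Multiply these variables by $t$ in the matrices of the minimal resolution. The complex remains a minimal resolution for every $t$, and at $t = 0$ it resolves a module of the stated form.
\end{proof}

\begin{theorem} \label{ThmUnique}
Let $M$ be a Cohen-Macaulay module with a pure resolution of type $\ee$. Then
\[ M^{\oplus \beta_0(E_\ee)} \sim E_\ee^{\oplus \beta_0(M)}. \]
\end{theorem}

\begin{proof}
Free modules need no argument. Otherwise we may assume by Lemma \ref{LemReduce} that $M$ has finite length. Take $D = \ee \setminus \{e_0\}$, so that $\ell = \beta_0(E_\ee)$, and apply Theorem \ref{ThmOne} with $s = 0$.
\end{proof}

\subsection{The moduli of pure resolutions}
Let $\kk = \CC$, fix $\ee = \{e_0 < \cdots < e_n\}$, and let $D = \ee \setminus \{e_0\}$. Let $\gM_b$ be the moduli stack of graded modules of finite length with a pure resolution of type $\ee$ and $b$ generators. It is the quotient of a variety of module structures on a fixed graded vector space by the group of graded automorphisms. As a topological space we take it to be the homotopy quotient. There are maps
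\[ \tau : \gM_b \to BGL(b), \quad M \mapsto M_{e_0}, \qquad\quad \sigma : BGL(b) \to \gM_{\ell b}, \quad U \mapsto U \te E_\ee . \]

\begin{theorem} \label{ThmModuli}
The map $\gM_b \to \gM_{\ell b}$ given by $M \mapsto M^{\oplus \ell}$ is homotopic to $\sigma\tau$. Consequently the following hold.
\begin{itemize}
\item[a.] Every cohomology class on $\gM_{\ell b}$ pulls back to a polynomial in the Chern classes of the bundle of generators on $\gM_b$.
\item[b.] The mapping telescopes of
\[ \gM_b \to \gM_{\ell b} \to \gM_{\ell^2 b} \to \cdots \quad \text{and} \quad BGL(b) \to BGL(\ell b) \to BGL(\ell^2 b) \to \cdots , \]
where all maps take $\ell$-fold direct sums, are weakly homotopy equivalent.
\end{itemize}
\end{theorem}

\begin{proof}
The formula for $M^{(t)}$ applies to families of modules. By Proposition \ref{ProLine} and Theorem \ref{ThmOne} there is a cofinite subset $T \subseteq \CC$, containing $0$ and $1$, such that $M^{(t)}$ belongs to $\gM_{\ell b}$ for all $t \in T$ and all $M$ in $\gM_b$. This gives a morphism $T \times \gM_b \to \gM_{\ell b}$. At $t = 0$ it is the $\ell$-fold direct sum.

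At $t = 1$, the map $M_{e_0} \te E_\ee \to \Psi M$ of Remark \ref{RemCanon} is defined in families and is bijective on each fiber. So the morphism is $\sigma\tau$ there. A path from $0$ to $1$ in $T$ gives the homotopy, and a. follows.

The composition $\tau\sigma$ is $U \mapsto U \te L$. Hence both telescopes in b. are equivalent to that of $\gM_b \to BGL(b) \to \gM_{\ell b} \to BGL(\ell b) \to \cdots$.
\end{proof}

\section{Lifting the decomposition when two columns are mixed}
\label{SecTwo}

With two mixed columns, $\Psi M$ need no longer be a direct sum of the $P_j$. We show that $\Psi\Psi M$ is the kernel of a map between two such sums. These sums depend only on the Betti diagram, and the maps between them form a vector space.

\begin{theorem} \label{ThmTwo}
Let $M$ be a Cohen-Macaulay module whose Betti diagram has at most two mixed columns.
\begin{itemize}
\item[a.] If $M'$ has the same Betti diagram, then $M^{\oplus N} \sim M'^{\oplus N}$ for some $N \geq 1$.
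\item[b.] Let $\beta(M) = \sum_\ee c_\ee\, \beta(E_\ee)$ be the Boij-S\"oderberg decomposition. Then for some $N \geq 1$ the numbers $Nc_\ee$ are integers and
\[ M^{\oplus N} \sim \bigoplus_\ee E_\ee^{\oplus Nc_\ee}. \]
\end{itemize}
\end{theorem}

\subsection{Presentation as a kernel}
Fix columns $p < q \leq n$ with $p+1 < n$. We consider nonzero modules of finite length whose Betti diagram $\beta$ satisfies the following conditions.
\begin{itemize}
\item[(i)] A degree outside $D$ occurs only in the columns $p$ and $q$. Those in column $p$ belong to the $(p+1)$'st gap, and those in column $q$ belong to the $q$'th gap.
\item[(ii)] No degree in $D$ occurs in more than one column.
\end{itemize}

\begin{proposition} \label{ProKernel}
Let $\beta(M)$ satisfy (i) and (ii).
\begin{itemize}
\item[a.] There is an exact sequence
\[ 0 \to \Psi M \to Y \to P \to 0, \qquad P = \bigoplus_{j \notin D} T_p(M)_j \te P_j , \]
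where $Y$ is of type $q$ and $\beta_{q,j}(Y) = \ell\, \beta_{q,j}(M)$ for $j \notin D$.
\item[b.] We have $\beta(\Psi M) = \ell\, \beta(M)$, and hence $M^{\oplus \ell} \sim \Psi M$.
\end{itemize}
\end{proposition}

\begin{proof}
a. Put $X = \Psi M$. Lemma \ref{LemClass} with $s = p+1$ gives an extension $Y$ of $P$ by $X$ whose connecting maps $T_{p+1}(P)_j \to T_p(X)_j$ are bijective for $j \notin D$. In degrees outside $D$, the module $P$ has Betti numbers only in column $p+1$. By Corollary \ref{CorOutside}, the module $X$ has them only in columns $p$ and $q$. The long exact sequence now shows that, for $j \notin D$, we have $T_i(Y)_j = 0$ if $i \neq q$, and $T_q(Y)_j = T_q(X)_j$.

b. By Corollary \ref{CorOutside} the equality holds in degrees outside $D$. It also holds in the degrees $d_1, \ldots, d_{p+1}$, since by (i) these lie below all the degrees outside $D$ which occur.

Let $k \geq p+2$. We claim that $d_k$ occurs in at most one column of $\beta(X)$. In $\beta(P)$ it can occur only in column $k$. In $\beta(Y)$ it occurs only in column $k-1$ if $k \leq q$, and only in column $k$ if $k > q$, by Lemma \ref{LemType}. For $k \leq q$ the long exact sequence therefore allows only column $k-1$ of $\beta(X)$.

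For $k > q$ it allows the columns $k-1$ and $k$. Suppose $d_k$ occurs in column $k-1$. By (\ref{EqMono}), the greatest degrees $t_k, \ldots, t_n$ of $X$ are then $n-k+1$ distinct numbers larger than $d_k$. They all belong to $D$, since the degrees outside $D$ are less than $d_{q+1}$. But $D$ has only $n-k$ such elements. This proves the claim.

The alternating sum $\sum_i (-1)^i \beta_{i,d_k}$ is determined by the Hilbert function, so it is the same for $X$ and $M^{\oplus \ell}$. Also $\beta(X) \geq \ell\, \beta(M)$ by Proposition \ref{ProLine}. Together with the claim, this gives equality in degree $d_k$.
\end{proof}

\subsection{The family of kernels}

\begin{proposition} \label{ProConnect}
Let $M$ and $M'$ have the same Betti diagram $\beta$, satisfying (i) and (ii). Then $M^{\oplus \ell^2} \sim M'^{\oplus \ell^2}$.
\end{proposition}

\begin{proof}
By Proposition \ref{ProKernel}, applied to $M$ and then to $\Psi M$, the module $\Psi\Psi M$ has Betti diagram $\ell^2\beta$ and is $\sim M^{\oplus \ell^2}$. The same holds for $M'$. So it suffices to show that $\Psi\Psi M \sim \Psi\Psi M'$.

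Apply $\Psi$ to the exact sequence in Proposition \ref{ProKernel}. The module $Y$ is of type $q$, and $P$ is zero or of type $p+1$. By Theorem \ref{ThmOne} we get an exact sequence
\[ 0 \to \Psi\Psi M \to Y_0 \xrightarrow{\ \varphi_M\ } P_0 \to 0 , \]
where
\[ Y_0 = \bigoplus_{j \notin D} P_j^{\oplus \ell\beta_{q,j}}, \qquad P_0 = \bigoplus_{j \notin D} P_j^{\oplus \ell\beta_{p,j}} \]
depend only on $\beta$. In the same way $\Psi\Psi M' = \ker \varphi_{M'}$.

Let $W$ be the vector space of homomorphisms $\varphi : Y_0 \to P_0$ which induce zero on $T_i(-)_j$ for all $i$ and all $j \notin D$. Let $W^\circ \subseteq W$ be the open subset where $\varphi$ is surjective and $T_i(\varphi)_d$ has maximal rank for all $i$ and all $d \in D$. The kernels form a flat family over $W^\circ$. Their Betti diagram is constant, by the long exact sequence of $\Tor$.

It remains to check that $\varphi_M$ belongs to $W^\circ$. For $j \notin D$, the map $T_i(\varphi_M)_j$ can be nonzero only if $i = q = p+1$. In that case its kernel has dimension $\beta_{q,j}(\Psi\Psi M) = \ell^2\beta_{q,j}$, which is the dimension of its source. So $\varphi_M \in W$.

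If $T_i(\varphi_M)_d$ had both a nonzero kernel and a nonzero cokernel for some $d \in D$, then $d$ would occur in the columns $i$ and $i-1$ of $\ell^2\beta$. This is excluded by (ii). So $\varphi_M \in W^\circ$, and likewise $\varphi_{M'} \in W^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmTwo}]
Part b. follows from a. by first clearing denominators and then taking $M'$ to be the direct sum.

For a., the module $M'$ is Cohen-Macaulay of the same codimension as $M$, since this can be read off from the Betti diagram. Codimension zero is trivial. By Lemma \ref{LemReduce} we may therefore assume that both modules have finite length. If $n = 1$, the minimal presentation matrices with the given degrees and nonzero determinant form an open subset of an affine space, and we are done.

Let $n \geq 2$, and choose $p < q$ such that no other column is mixed. If $(p,q) = (n-1,n)$ we pass to $M^\vee$ and $M'^\vee$, which replaces this pair by $(0,1)$. So we may assume $p+1 < n$. Take $D = \{ m_i \mid i \neq q \}$.

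For $i \neq p,q$ we have $m_i = t_i$. By (\ref{EqMono}) this degree is smaller than all degrees in later columns and larger than all degrees in earlier columns. Also $m_p$ occurs only in column $p$. This gives (ii). It also shows that the degrees in column $p$ other than $m_p$ have exactly $m_0, \ldots, m_p$ from $D$ below them, and that the degrees in column $q$ have exactly $m_0, \ldots, m_{q-1}$ below them. This gives (i), and Proposition \ref{ProConnect} applies.
\end{proof}

\begin{remark}
Proposition \ref{ProConnect} also covers some diagrams with three mixed columns $o < p < q$. Suppose that $p+1 < n$, and that column $o$ contains exactly two degrees, both smaller than all degrees in column $p$. Then (i) and (ii) hold when $D$ is the set of degrees outside the columns $p$ and $q$. So the conclusions of Theorem \ref{ThmTwo} hold for these diagrams as well.

For a general diagram two difficulties remain. The functor $\Psi$ may create cancelling pairs in the degrees of $D$. And the single map $\varphi$ is replaced by a longer complex, whose differentials satisfy quadratic equations. We do not know whether Theorem \ref{ThmTwo} holds for all Cohen-Macaulay modules.
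\end{remark}

\end{document}
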